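\documentclass[preprint]{elsarticle}
\usepackage{amsthm,amssymb,amsmath}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\divi}{div}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\renewcommand{\theenumi}{\alph{enumi}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newproof{pf}{Proof}
\newproof{startpf}{Start of proof of Theorem \ref{main}}
\newproof{eproof}{End of proof of Theorem \ref{main}}
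\newproof{pot1}{Proof of Theorem \ref{ext}}
\newproof{pot2}{Proof of Theorem \ref{neron}}

\begin{document}
\title{A criterion for the existence of N\'eron models of varieties of
arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a smooth projective variety with semiample canonical class over a
discretely valued field with residue field $\CC$, we give a necessary and
sufficient condition for the existence of its N\'eron models over all finite
extensions: the torus bundles over the strata of its minimal model must be
smooth and contain no affine line.
\end{abstract}

\begin{keyword}
extending a morphism \sep N\'eron model \sep smooth fibration \sep minimal model
\sep klt singularity\\
\MSC[2020] 14D06, 14E30, 14G20
\end{keyword}

\maketitle

\section*{Introduction}
Let $R$ be a discrete valuation ring with fraction field $K$, and let $X$ be a
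smooth $K$-variety. A \emph{N\'eron model} of $X$ is a smooth separated
$R$-scheme $N$ of finite type, with generic fiber $X$, such that for every
smooth $R$-scheme $Y$ every $K$-morphism $Y_K\to X$ extends to an $R$-morphism
$Y\to N$. It is classical that abelian varieties have N\'eron models
\cite{BLR}, and Liu and Tong \cite{LT} proved that smooth projective curves of
positive genus have them too. For other varieties one has Kanev's criterion
\cite{Ka}: a morphism from a fiberwise dense open subset of a smooth fibration
to a proper scheme over the base extends as soon as the closure of its graph has
finite fibers. This concerns one morphism at a time, and raises the question of
which targets admit a model to which \emph{all} morphisms extend. A sufficient
condition is given in \cite[Proposition~4.13]{LT}: if $X$ has a proper regular
model with no rational curve in its geometric fibers, then the smooth locus of
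that model is the N\'eron model (see also \cite{Qu}). This condition is not
necessary, even for curves, and it is not stable under extension of $K$.

We determine the varieties which, like curves and abelian varieties, have a
N\'eron model over every finite extension of $K$. From now on $R$ is the
henselization of $\CC[t]$ at $t=0$, and $X$ is a smooth, projective,
geometrically connected $K$-variety of dimension $n\geq1$. The finite extensions
of $K$ are the fields $K_e=K(t^{1/e})$, with valuation rings $R_e$.

A \emph{dlt model} of $X$ is a normal projective model $\cX$ over $R$ whose
special fiber $D=D_0+\dots+D_l$ is reduced, with $\QQ$-Cartier components $D_i$,
and such that $(\cX,D)$ is dlt. It is \emph{minimal} if $K_{\cX/R}$ is nef. If
$K_X$ is semiample, then $X_{K_d}$ has a minimal dlt model for some $d$
\cite{NX,KNX}. For $\mu\in\ZZ^l$ put $D_\mu=\sum_{i=1}^l\mu_iD_i$, and let
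\begin{equation}\label{eV}
V=\Spec_{\cX}\bigoplus_{\mu\in\ZZ^l}\cO_{\cX}(D_\mu)\,
x_1^{\mu_1}\cdots x_l^{\mu_l},\qquad x_0=t/(x_1\cdots x_l).
\end{equation}
Then $x_0,\dots,x_l$ are regular functions on $V$. For each nonempty
$J\subset\{0,\dots,l\}$ let $T_J\subset V$ be the closed subscheme
\[
x_j=0\quad(j\in J),\qquad x_i=1\quad(i\notin J).
\]
It lies over the open stratum
$D_J^\circ=\bigcap_{j\in J}D_j\setminus\bigcup_{i\notin J}D_i$. If the $D_i$ are
Cartier, $T_J$ is a principal $\Gm^{|J|-1}$-bundle over $D_J^\circ$. In general
it is a Seifert bundle, which records the orbifold structure of the stratum. An
\emph{affine line} in a $\CC$-scheme is a nonconstant morphism from $\AF^1$ to
it. Our first result is a criterion for extending morphisms which imposes no
condition on the morphism.

\begin{theorem}\label{ext}
Let $\cX$ be a dlt model of $X$ such that no $T_J$ contains an affine line. Let
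$e\geq1$ and let $Y$ be a smooth $R_e$-scheme. Then every $K$-morphism
$Y_{K_e}\to X$ extends uniquely to an $R$-morphism $Y\to\cX$.
\end{theorem}

It enters the proof of the following criterion.

\begin{theorem}\label{neron}
Let $\cX$ be a minimal dlt model of $X_{K_d}$ over $R_d$. The following
conditions are equivalent:
\begin{enumerate}
\item $X_L$ has a N\'eron model for every finite extension $L$ of $K$;
\item every $T_J$ is smooth and contains no affine line.
\end{enumerate}
If they fail, there is an $e_0$ such that $X_{K_e}$ has no N\'eron model
whenever $e_0$ divides $e$. The implication \textup{(b)}$\Rightarrow$\textup{(a)}
holds for every dlt model, minimal or not.
\end{theorem}

When the $D_i$ are Cartier, Condition~(b) says that $\cX$ is strictly semistable
and that no open stratum of $D$ contains an affine line. The latter property is
the Mori hyperbolicity of Lu and Zhang \cite{LZ}. In particular, if $D$ is
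irreducible, then (a) holds if and only if $\cX$ is smooth and $D$ contains no
rational curve.

The existence of a minimal model is a mild assumption. Condition~(a) implies
that $X$ contains no rational curve over $\overline K$ (Lemma~\ref{rat}), so
$K_X$ is nef by Mori's theorem. Theorem~\ref{neron} therefore decides (a) for all
varieties of general type and all varieties of dimension at most three. Any
variety which it leaves out would be a counterexample to the abundance
conjecture. We do not treat positive residue characteristic, and we give no
criterion for existence over a single field.

The main point is that N\'eron models force the minimal model to be nonsingular
in the sense of (b). Consider, for example, a Lefschetz pencil of very ample
divisors in a complex abelian variety of dimension at least three, localized at
a nodal member. Its generic fiber $X$ has a N\'eron model over $K$ by
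\cite[Proposition~4.13]{LT}. The pencil is a minimal dlt model with irreducible
singular special fiber, so $X_{K_e}$ has no N\'eron model for sufficiently
divisible $e$. Thus the theorem of Liu and Tong does not extend to any dimension
$n\geq2$, even for subvarieties of abelian varieties. In the other direction,
N\'eron's theorem shows that (b) holds for every minimal dlt model of an abelian
variety; for the relation between N\'eron models and minimal models in that case
see Koll\'ar \cite{Ko25}.

The paper is organized as follows. In Section~\ref{s1} we prove
Theorem~\ref{main}, the local smoothness statement behind
(a)$\Rightarrow$(b). We rescale a model around a klt point so that its special
fiber becomes a cone, show that the N\'eron model contracts this cone, and
compare volume forms as the scaling factor tends to $1$. The comparison is a form
of the weight inequality for minimal models of Nicaise and Xu \cite{NX}. The
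contraction of the cone rests on a recent theorem of Z.~Xu \cite{ZX} on rational
curves in the smooth locus of a Fano variety. That a rational curve in a special
fiber can obstruct extension over a ramified base is familiar from the example of
Raynaud, Ogus and Gabber (see \cite{VZ}). In Section~\ref{s2} we prove
Theorem~\ref{ext} and Theorem~\ref{neron}, using the closure of the graph as in
\cite{Ka} and the tame descent of Edixhoven \cite{Ed}.

\medskip\noindent
\emph{Notation.} A model is a flat separated scheme of finite type with the given
generic fiber. The special fiber of $Z$ is denoted by $Z_0$, and its relative
dualizing sheaf has reflexive powers $\omega^{[m]}$. Each $R_e$ is isomorphic to
$R$, so statements about $R$ apply to its finite extensions. Schemes of finite
type over $R$ come from families over complex curves, so the usual results of
birational geometry apply to them; our terminology is that of \cite{KM}. We fix
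an absolute value on $\overline K$ associated with the valuation. We shall often
use that every closed point of the special fiber of a model lies on a section
after a finite extension of $R$.

\section{The main theorem}\label{s1}

\begin{theorem}\label{main}
Let $\cX$ be a normal projective model of $X$ with reduced special fiber $D$.
Suppose that $(\cX,D)$ is log canonical and that $\cL=\omega_{\cX/R}^{[m]}$ is a
nef line bundle for some $m\geq1$. Let $R'$ be a finite extension of $R$, with
fraction field $K'$, and let $\cW$ be a quasi-projective model of $X_{K'}$ over
$R'$. Suppose that:
\begin{enumerate}
\item the special fiber $T=\cW_0$ is normal and klt;
\item the projection $X_{K'}\to X$ extends to $\varphi:\cW\to\cX$, and
$\varphi^*\cL=\omega_{\cW/R'}^{[m]}$ as extensions of
$\omega_{X_{K'}}^{\otimes m}$;
\item $X_L$ has a N\'eron model for every finite extension $L$ of $K'$.
\end{enumerate}
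Then $\cW$ is smooth over $R'$ and $T$ contains no affine line.
\end{theorem}

\begin{startpf}
For $\sigma\in X(\overline K)$ choose a basis of the line $\sigma^*\omega_X$. If
$\alpha$ is a pluricanonical form regular at $\sigma$, write $\|\alpha\|$ for the
absolute value of the coefficient of $\alpha(\sigma)$.

\emph{Step 1}. Let $R''$ be a finite extension of $R$, let $N$ be a smooth model
of $X_{K''}$ over $R''$, and let $\sigma\in X(K'')$ extend to a section of $N$.
Let $\omega$ generate $\cL$ at the specialization of $\sigma$ in $\cX$, and let
$\eta$ generate $\omega_{N/R''}$ at its specialization in $N$. We claim that
\begin{equation}\label{ewt}
\|\omega\|\leq\|\eta\|^m .
\end{equation}
Let $Z$ be the normalization of the closure of $X_{K''}$ in $N\times_R\cX$, with
projections $a:Z\to N$ and $b:Z\to\cX$. The morphism $a$ is projective and
birational. The line bundles $a^*\omega_{N/R''}^{\otimes m}$ and $b^*\cL$ agree
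on the generic fiber, so
$a^*\omega_{N/R''}^{\otimes m}=b^*\cL\otimes\cO_Z(F)$ for a Cartier divisor $F$
supported on $Z_0$. Since $\cL$ is nef, $-F$ is $a$-nef.

If $\alpha$ is a local section of $\cL$, then $\alpha\otimes(dt/t)^{\otimes m}$
is a section of $\cO(m(K_{\cX}+D))$. Since $(\cX,D)$ is log canonical, it has a
pole of order at most $m$ along every divisor over its domain of definition. This
property persists in finite extensions of the function field. If $\tau$ is a
uniformizer of $R''$ which is a root of $t$, then $dt/t$ is a constant multiple
of $d\tau/\tau$. It follows that $a_*F\geq0$. The negativity lemma
\cite[Lemma~3.39]{KM} gives $F\geq0$, and evaluating along the lift of $\sigma$
to $Z$ yields \eqref{ewt}.

\emph{Step 2}. Let $x\in T$ be a closed point. If $n=1$, then $T$ is smooth by
(a), so suppose $n\geq2$. Enlarging $R'$, which changes neither $T$ nor the
assumptions, we may suppose that $\cW$ has a section $\sigma$ through $x$. This
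section stays fixed. Let $\pi$ be a uniformizer of $R'$, and let $\Spec A$ be an
affine neighborhood of $x$ such that $\bar A=A/\pi A$ is a domain.

The klt singularity $(T,x)$ has a Koll\'ar component $S$
\cite[Lemma~1]{Xu14}. We use the following properties of its valuation ideals
$\fa_j=\{f\in\bar A:\ord_Sf\geq j\}$ (see \cite[Section~2]{LX}). The ideal
$\fa_1$ is the maximal ideal of $x$, the algebra $\bigoplus_j\fa_j$ is finitely
generated, and
\[
C=\Spec\bigoplus_{j\geq0}\fa_j/\fa_{j+1}
\]
is a normal klt variety of dimension $n$.

Choose generators $f_1,\dots,f_s$ of the $R'$-algebra $A$ whose images $\bar f_i$
are nonzero elements of $\fa_1$, and give $f_i$ the weight
$w_i=\ord_S\bar f_i$. By finite generation we may choose them so that every
$\fa_j$ is spanned by the monomials in the $\bar f_i$ of weight at least $j$. Put
$w=\max w_i$. For $e\geq1$ let $R'_e=R'[\tau]$, where $\tau^e=\pi$, and set
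\[
\cW_e=\Spec A_e,\qquad
A_e=R'_e[f_1/\tau^{w_1},\dots,f_s/\tau^{w_s}]\subset A\otimes_{R'}K'_e .
\]
We claim that, for all large $e$, $\sigma$ is a section of $\cW_e$ and the
special fiber of $\cW_e$ is $C$.

The first assertion holds for $e\geq w$, since $f_i(\sigma)\in\pi R'$. For the
second, write $\CC[C]=\CC[F_1,\dots,F_s]/(h_1,\dots,h_k)$, where $F_i$ maps to
the initial form of $\bar f_i$ and $h_j$ is homogeneous of weight $d_j$. Since
$h_j(\bar f)\in\fa_{d_j+1}$, there is a relation
\[
h_j(f)+h_j'(f)+\pi h_j''(f)=0
\]
in $A$, where all monomials of $h'_j\in\CC[F]$ have weight greater than $d_j$,
and $h''_j\in R'[F]$. Divide it by $\tau^{d_j}$. For $e>d_j$ we obtain
$h_j(f_1/\tau^{w_1},\dots,f_s/\tau^{w_s})\in\tau A_e$. Hence $A_e/\tau A_e$ is a
quotient of $\CC[C]$ for large $e$. It is nonzero because of the section
$\sigma$, so it has dimension $n$ by flatness. As $\CC[C]$ is a domain of
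dimension $n$, the claim follows.

\emph{Step 3}. Let $\cU_e$ be the smooth locus of $\cW_e$ over $R'_e$. Its
special fiber is $C_{\reg}$, and its generic fiber is open in $X_{K'_e}$. We
postpone the proof of the following statement.

\smallskip\noindent
$(*)$ \emph{For every large $e$ there is a finite extension $R''$ of $R'_e$ such
that the canonical morphism from $\cU_e\otimes R''$ to the N\'eron model $N$ of
$X_{K''}$ maps $C_{\reg}$ to a single point $z$.}
\smallskip

Assuming $(*)$, we prove that $\cW$ is smooth at $x$. Let $U$ be an affine
neighborhood of $z$ in $N$ with \'etale coordinates $y_1,\dots,y_n$ over $R''$.
Every $y\in\cO(U)$ is a rational function on the normal scheme
$\cW_e\otimes R''$, regular along $C_{\reg}$. If a polar divisor of $y$ met the
Cartier divisor $C$, the intersection would have dimension at least $n-1$, and so
would meet $C_{\reg}$. Hence $y$ is regular along all of $C$. Thus the rational
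map $\cW_e\otimes R''\dashrightarrow U$ is a morphism near $C$ and maps $C$ to
$z$. In particular $\sigma$ specializes to $z$ in $N$.

The relative differentials of $\cW_e\otimes R''$ are generated by the
$d(f_i/\tau^{w_i})$. Writing $df_I=df_{i_1}\wedge\dots\wedge df_{i_n}$ for
$I=(i_1,\dots,i_n)$, we obtain at $\sigma$
\[
\|dy_1\wedge\dots\wedge dy_n\|\leq|\tau|^{-nw}\max_I\|df_I\| .
\]
Let $\omega$ generate $\cL$ at $\varphi(x)$. By \eqref{ewt},
\[
\|\omega\|\leq|\pi|^{-mnw/e}\max_I\|df_I\|^m .
\]
Only the factor $|\pi|^{-mnw/e}$ depends on $e$, and it tends to $1$. Therefore
$\|\omega\|\leq\|df_I\|^m$ for some $I$.

By (b), $\omega$ generates $\omega^{[m]}_{\cW/R'}$ at $x$, so
$(df_I)^{\otimes m}/\omega$ is a regular function near $x$. Its value on $\sigma$
has absolute value at least $1$, so it is a unit at $x$. It follows that, near
$x$, the morphism $f_I:\cW\to\AF^n_{R'}$ is \'etale at all points where $\cW$ is
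smooth over $R'$, and in particular in codimension one. We apply purity of
ramification \cite[Tag~0EA4]{St}: a morphism of finite type from a normal scheme
to a regular scheme which is \'etale in codimension one is \'etale. Hence $f_I$
is \'etale at $x$, and $\cW$ is smooth at $x$.
\end{startpf}

It remains to prove $(*)$ and to exclude affine lines. Both follow from the fact
that N\'eron models contract affine lines after enough ramification.

\begin{lemma}\label{lines}
Let $\cU$ be a smooth quasi-projective $R$-scheme with a $K$-morphism
$\cU_K\to X$. Let $M$ be a smooth affine complex variety and let
$\gamma:\AF^1\times M\to\cU_0$ be a morphism. For all large $e$ the following
holds. If $X_{K_e}$ has a N\'eron model $N$, and $\nu:\cU\otimes R_e\to N$ is the
induced morphism, then $\nu\circ\gamma$ is constant on $\AF^1\times\{q\}$ for
every $q\in M$.
\end{lemma}

\begin{pf}
By Jouanolou's device there is an affine scheme which is a torsor under a vector
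bundle on $\cU$. Since $\AF^1\times M$ is affine, $\gamma$ lifts to it. So we may
suppose that $\cU$ is affine. Put $\Lambda=\cO(M)\otimes_{\CC}R$. As $\cU$ is
smooth, there are an \'etale $\Lambda[u]$-algebra $E$ with $E/tE=\cO(M)[u]$, and
an $R$-morphism $Z=\Spec E\to\cU$ inducing $\gamma$ on the special fiber
\cite[Tag~07M7]{St}.

Write $E=\Lambda[u][z_1,\dots,z_k]/(F_1,\dots,F_k)$ with invertible Jacobian
determinant \cite[Tag~00U9]{St}. Translating the $z_i$, we may suppose that
$z_i\in tE$. Modulo $t$, the $F_i$ then vanish at $z=0$, and the matrix
$(\partial F_i/\partial z_j)(u,0)$ is invertible over $\cO(M)[u]$. Multiplying by
its inverse, we may suppose that
\[
F_i=z_i+Q_i+tH_i,\qquad Q_i\in(z_1,\dots,z_k)^2 .
\]
Let $\delta$ bound the degrees in $u$ of the $Q_i$ and $H_i$. Let
$e\geq2\delta+2$ and $\tau=t^{1/e}$. Then
\[
G_i(v,\zeta)=\tau^{-\delta-1}F_i(v/\tau,\tau^{\delta+1}\zeta)
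\]
has coefficients in $\Lambda\otimes_RR_e$ and is congruent to $\zeta_i$ modulo
$\tau$. Let $Y$ be the spectrum of
$(\Lambda\otimes_RR_e)[v,\zeta]/(G_1,\dots,G_k)$. It is smooth over $R_e$ along
its special fiber $\AF^1\times M$, by the Jacobian criterion, and its generic
fiber is $Z_{K_e}$. So $Y$ is smooth over $R_e$.

The formulas $v=\tau u$ and $\zeta_i=z_i/\tau^{\delta+1}$ define a morphism
$Z\otimes R_e\to Y$. It is the identity on the generic fiber and is
$(u,q)\mapsto(0,q)$ on the special fiber. By the N\'eron property,
$Y_{K_e}\to X_{K_e}$ extends to $Y\to N$. The compositions
$Z\otimes R_e\to Y\to N$ and $Z\otimes R_e\to\cU\otimes R_e\to N$ agree on the
generic fiber, hence everywhere. This proves the lemma.
\end{pf}

The next proposition is deduced from the following theorem of Z.~Xu
\cite[Theorem~1.1 and Corollary~1.2]{ZX} (see also \cite[Corollary~1.2]{XX}):
\emph{the smooth locus of a complex klt Fano variety contains a very free
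rational curve.} This is the only place where that result is used.

\begin{proposition}\label{cone}
Let $C$ be a normal klt affine complex variety whose coordinate ring is
nonnegatively graded, with $\CC$ in degree zero. Then there are a smooth affine
variety $M$ and a morphism $\gamma:\AF^1\times M\to C_{\reg}$ such that
$q\mapsto(\gamma(0,q),\gamma(1,q))$ is a dominant morphism $M\to C\times C$.
\end{proposition}

\begin{pf}
Let $P=\Proj\CC[C][a_1,a_2]$, where $a_1$ and $a_2$ have degree one. The cone
$C\times\AF^2$ is klt, and $\Gm$ acts freely on it outside a subset of
codimension two. By the correspondence between klt cones and log Fano pairs
\cite{Ko04}, $P$ is a klt Fano variety, the orbifold boundary being zero. Put
\[
\tilde P=C_{\reg}\times(\AF^2\setminus0),\qquad P^\circ=\tilde P/\Gm .
\]
Then $P^\circ$ is a smooth open subset of $P$ whose complement has codimension at
least two. A general deformation of a very free curve in $P_{\reg}$ lies in
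$P^\circ$ \cite[II.3.7]{Ko96}. By Xu's theorem there are therefore a smooth
affine variety $M'$ and a family of very free curves
$g:\PP^1\times M'\to P^\circ$ whose two-point evaluation
$\PP^1\times\PP^1\times M'\to P^\circ\times P^\circ$ is dominant.

The $\Gm$-torsor $\tilde P\to P^\circ$ corresponds to the dual of an ample line
bundle. After shrinking $M'$, its pull-back by $g$ corresponds to
$\cO_{\PP^1}(-k)$ for some $k>0$. Thus $g$ lifts to
\[
\tilde g:(\AF^2\setminus0)\times M'\to\tilde P,\qquad
\tilde g(\lambda a,q)=\lambda^k\cdot\tilde g(a,q)\quad(\lambda\in\Gm).
\]
Let $M$ be the product of $M'$ with the variety of bases $(a,b)$ of $\CC^2$. The
image of the morphism $M\to\tilde P\times\tilde P$,
$(q,a,b)\mapsto(\tilde g(a,q),\tilde g(b,q))$, dominates $P^\circ\times P^\circ$
and is stable under $\Gm\times\Gm$. So this morphism is dominant. We take for
$\gamma(u,(q,a,b))$ the first component of $\tilde g((1-u)a+ub,q)$.
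\end{pf}

\begin{eproof}
Apply Lemma~\ref{lines} to the $R'_e$-scheme $\cU_e$ and to the family $\gamma$
given by Proposition~\ref{cone}. By (c) we obtain a finite extension $R''$ such
that $\nu:\cU_e\otimes R''\to N$ satisfies $\nu(c)=\nu(c')$ for a dense set of
pairs $(c,c')\in C_{\reg}\times C_{\reg}$. Hence $\nu$ is constant on $C_{\reg}$.
This proves $(*)$, so $\cW$ is smooth.

Let $R''$ be any finite extension of $R'$, let $N$ be the N\'eron model of
$X_{K''}$, and let $\nu:\cW\otimes R''\to N$ be the canonical morphism. Every
closed point $x\in T$ lies on a section. By (b), inequality \eqref{ewt} for this
section says that the Jacobian of $\nu$ is a unit at $x$. Thus $\nu$ is \'etale
along $T$ and contracts no curve of $T$. An affine line in $T$ would be
contracted for suitable $R''$, by Lemma~\ref{lines} with $M$ a point. So there is
none, and the theorem is proved.
\end{eproof}

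\section{A criterion for the existence of N\'eron models}\label{s2}

We begin by showing that the schemes $T_J$ are special fibers of models of $X$.
Let $\cX$ be a dlt model of $X$, and let $r\geq1$ be such that all $rD_i$ are
Cartier. The functions $x_i$ of \eqref{eV} define a morphism
\[
\xi:V\longrightarrow B=\Spec R[x_0,\dots,x_l]/(x_0\cdots x_l-t).
\]
Let $p=(p_0,\dots,p_l)$ be a vector of nonnegative integers with sum $|p|=e\geq1$,
and let $\tau=t^{1/e}$. We denote by $\cX_p$ the pull-back of $\xi$ along the
morphism $\Spec R_e\to B$ given by $x_i=\tau^{p_i}$.

\begin{proposition}\label{models}
Let $J=\{i:p_i>0\}$.
\begin{enumerate}
\item $\cX_p$ is a quasi-projective model of $X_{K_e}$. Its special fiber is
$T_J$, which is normal and klt if it is nonempty.
\item If $\omega^{[m]}_{\cX/R}$ is a line bundle, its pull-back to $\cX_p$ is
$\omega^{[m]}_{\cX_p/R_e}$, compatibly with the identification on the generic
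fiber.
\item Let $Y$ be a normal flat $R_e$-scheme of finite type. An $R$-morphism
$\psi:Y\to\cX$ lifts to an $R_e$-morphism $Y\to\cX_p$ if and only if
$\psi^*(rD_i)=\divi(\tau^{rp_i})$ for all $i$.
\end{enumerate}
\end{proposition}

\begin{pf}
(a) The scheme $V$ is normal. The summands of \eqref{eV} with $\mu\in r\ZZ^l$
define a $\Gm^l$-torsor $V'\to\cX$. The morphism $V\to V'$ is finite, and it is
\'etale over the open set where all $D_i$ are Cartier. That set contains the
simple normal crossings locus of $(\cX,D)$, and $\divi(x_i)$ is the pull-back of
$D_i$. By \cite[Proposition~5.20]{KM} the pair $(V,\sum\divi(x_i))$ is therefore
dlt. In particular $V$ is Cohen--Macaulay \cite[Theorem~5.22]{KM}.

By \cite[Theorem~4.16]{Ko13} the set $\{x_j=0,\ j\in J\}$ is a disjoint union of
normal log canonical centers of codimension $|J|$, whose generic points lie over
the simple normal crossings locus. As a scheme it is Cohen--Macaulay and
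generically reduced, hence reduced. By adjunction its open subset $W_J$, where
$x_i\neq0$ for $i\notin J$, is klt.

The torus $G=\{g\in\Gm^{l+1}:\prod g_i=1\}$ acts on $V$ and $B$, and $\xi$ is
equivariant. The scheme $W_J$ is the preimage of a $G$-orbit $O_J\subset B_0$, on
which a subtorus of $G$ acts simply transitively. Hence
$W_J\cong T_J\times O_J$. So $T_J$ is normal and klt of pure dimension $n$, and
its generic points lie over the simple normal crossings locus. This applies to
every nonempty $J$, so all nonempty fibers of $\xi$ over closed points of $B_0$
have dimension $n$. Since $B$ is regular and $V$ is Cohen--Macaulay, $\xi$ is
flat. Over $K$ it is the projection $X\times B_K\to B_K$. Finally $V$ is affine
over $\cX$. This proves (a).

(b) The scheme $\cX_p$ is normal, so it suffices to compare the two sheaves at
the generic points of $T_J$. \'Etale locally on the simple normal crossings locus
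there are equations $z_i$ of the $D_i$ with $\prod z_i=t$, where $z_i=1$ for the
components which do not pass through the point. There $V$ is given by
$z_i=x_iu_i$, with units $u_i$ such that $\prod u_i=1$. Relative to $B$ one has
$dz_i/z_i=du_i/u_i$. So the standard logarithmic generator of $\omega_{\cX/R}$
pulls back to a generator of $\omega_{V/B}$, and (b) follows by base change.

(c) By flatness, the structure sheaf of $\cX_p$ is the algebra of rational
functions generated over $R_e$ by the $\tau^{\langle\mu,p\rangle}f$, where
$f\in\cO_{\cX}(D_\mu)$ and $\langle\mu,p\rangle=\sum_{i\geq1}\mu_ip_i$. If the
condition holds, then $(\tau^{\langle\mu,p\rangle}\psi^*f)^r$ is regular, because
$f^r\in\cO_{\cX}(rD_\mu)$. By normality $\tau^{\langle\mu,p\rangle}\psi^*f$ is
regular, so $\psi$ lifts. Conversely, taking $D_\mu=\pm rD_i$ gives the condition
for $i\geq1$. The case $i=0$ then follows from $\sum D_i=\divi(t)$.
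\end{pf}

\begin{pot1}
Uniqueness is clear, and we may suppose that $Y$ is affine and integral. Let
$\Gamma\subset Y\times_R\cX$ be the closure of the graph. The projection
$\Gamma\to Y$ is proper and is an isomorphism on the generic fiber. If its fibers
are finite, it is an isomorphism by Zariski's main theorem. Suppose, on the
contrary, that two distinct closed points of $\Gamma$ lie over a closed point
$y\in Y_0$. After enlarging $e$ they lie on sections of $\Gamma$. We obtain
sections $\sigma_1,\sigma_2$ of $Y$ through $y$ whose images in $X$ have
different specializations in $\cX$.

\emph{Step 1}. We reduce to relative dimension one. Choose an \'etale morphism
from a neighborhood of $y$ to $\AF^k_{R_e}$. The images of $\sigma_1$ and
$\sigma_2$ have the form $\alpha$ and $\alpha+\tau v$, where $\tau$ is a
uniformizer and $\alpha,v\in R_e^k$. Pull the neighborhood back along
$\AF^1_{R_e}\to\AF^k_{R_e}$, $u\mapsto\alpha+uv$. The result is a smooth relative
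curve. Its sections $(\sigma_1,0)$ and $(\sigma_2,\tau)$ pass through the same
closed point $(y,0)$. So we may suppose that $Y$ is an integral affine relative
curve.

\emph{Step 2}. Embed $Y$ as an open subset in a projective flat $R_e$-scheme
$\bar Y$ with smooth generic fiber. By the stable reduction theorem for maps
\cite{FP}, after enlarging $e$ the graph $\bar Y_{K_e}\to\bar Y\times_R\cX$
extends to a stable map $(a,b):Z\to\bar Y\times_R\cX$. The fiber $a^{-1}(y)$
contains the two distinct specializations of $\sigma_1$ and $\sigma_2$, so it is
a connected curve. Since $Y$ is regular of dimension two, $R^1a_*\cO_Z$ vanishes
on $Y$. Hence $a^{-1}(y)$ is a tree of smooth rational curves. Since $Y_0$ is
smooth, this tree meets the rest of $Z_0$ in exactly one point. It therefore has
a component $E$ which meets the other components of $Z_0$ in exactly one point.
As $a$ contracts $E$, stability implies that $b$ does not.

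Let $Z^\circ$ be the complement in $Z$ of the components of $Z_0$ other than $E$.
It is smooth over $R_e$, with special fiber $\AF^1$. Each $b^*(rD_i)$ is an
effective Cartier divisor supported on this fiber, say
$b^*(rD_i)=\divi(\tau^{p_i})$, and $|p|=er$. By Proposition~\ref{models}(c) the
morphism $Z^\circ\otimes R_{er}\to\cX$ lifts to $\cX_p$. On special fibers we get
a morphism $\AF^1\to T_J$ whose composition with $T_J\to\cX$ is nonconstant. This
contradicts the hypothesis.
\end{pot1}

The following lemma is the construction of Edixhoven \cite{Ed}, in the form in
which we need it.

\begin{lemma}\label{descent}
Let $q\geq1$ and let $H$ be the Galois group of $K_q/K$. Let $M$ be a smooth
model of $X_{K_q}$ over $R_q$ to which the action of $H$ extends. Suppose that
for every smooth $R$-scheme $Y$ and every $K$-morphism $Y_K\to X$, the induced
morphism $Y_{K_q}\to X_{K_q}$ extends to $Y\otimes R_q\to M$. Then $X$ has a
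N\'eron model. In particular, $X$ has a N\'eron model if $X_{K_q}$ has one.
\end{lemma}

\begin{pf}
The extension $R_q/R$ is totally ramified and the generic fiber of $M$ is
projective. So every geometric point of the functor $\Res_{R_q/R}M$ factors
through an affine open subset of $M$. As in \cite[7.6]{BLR}, this functor is
therefore represented by a smooth separated $R$-scheme of finite type. The fixed
locus $N=(\Res_{R_q/R}M)^H$ is a closed subscheme, smooth over $R$ by
\cite[Proposition~3.4]{Ed}. Its generic fiber is $X$ by Galois descent. For $Y$
smooth over $R$, an extension $Y\otimes R_q\to M$ is unique, hence equivariant.
Thus
\[
\Hom_R(Y,N)=\Hom_{R_q}(Y\otimes R_q,M)^H=\Hom_K(Y_K,X).
\]
The last assertion follows because $H$ acts on a N\'eron model of $X_{K_q}$ by
functoriality.
\end{pf}

\begin{pot2}
By Lemma~\ref{descent}, if $X_{K_{e_0}}$ has no N\'eron model, then $X_{K_e}$ has
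none for any multiple $e$ of $e_0$. This proves the statement about $e_0$. It
also shows that (a) holds for $X$ if and only if it holds for $X_{K_d}$. So we
may suppose that $d=1$.

Assume (a). Given $J$, choose $p$ with support $J$. By
Proposition~\ref{models}(a),(b), Theorem~\ref{main} applies to $\cW=\cX_p$. Hence
$T_J$ is smooth and contains no affine line.

Assume now that (b) holds for a dlt model $\cX$, and let $e\geq1$. The finitely
many models $\cX_p$ with $|p|=er$ are smooth over $R_{er}$. Let $M$ be the scheme
obtained by gluing them along their common generic fiber. By
Proposition~\ref{models}(c), a point of $X$ with values in a discrete valuation
ring dominating $R_{er}$ extends to at most one $\cX_p$. So $M$ is separated. The
Galois group of $K_{er}/K_e$ multiplies $t^{1/er}$ by roots of unity, so it
preserves each $\cX_p$ and acts on $M$.

Let $Y$ be smooth over $R_e$, and let $Y_{K_e}\to X$ be a $K$-morphism. By
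Theorem~\ref{ext} it extends to $\psi:Y\to\cX$. We claim that it extends to
$Y\otimes R_{er}\to M$. The question is local, so we may suppose that $Y$ is of
finite type and that $Y_0$ is nonempty and irreducible. Then
$\psi^*(rD_i)=p_iY_0$ for nonnegative integers $p_i$ with sum $er$. On
$Y\otimes R_{er}$ this divisor is $\divi(\tau^{rp_i})$, where $\tau=t^{1/er}$. By
Proposition~\ref{models}(c), $\psi$ lifts to $Y\otimes R_{er}\to\cX_p\subset M$,
as claimed. Lemma~\ref{descent}, applied over $R_e$ with $q=r$, shows that
$X_{K_e}$ has a N\'eron model.
\end{pot2}

We end with the observation used in the Introduction to discuss the scope of
Theorem~\ref{neron}.

\begin{lemma}\label{rat}
If $X$ has a N\'eron model $N$, then every $K$-morphism $f:\PP^1_K\to X$ is
constant. Hence Condition~\textup{(a)} of Theorem~\ref{neron} implies that
$X_{\overline K}$ contains no rational curve.
\end{lemma}

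\begin{pf}
Let $P$ and $P'$ be the models of $\PP^1_K$ isomorphic to $\PP^1_R$ with affine
coordinates $u$ and $u/t$. The morphism $f$ extends to $P\to N$ and to $P'\to N$.
The rational map $P'\dashrightarrow P$ sends the affine part of $P'_0$ to the
point $u=0$. So $P'\to N$ contracts $P'_0$ to a point. Since $P'$ is proper over
the local ring $R$, its whole image lies in an affine neighborhood of that point.
Therefore $f$ is constant.
\end{pf}

\end{document}
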